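\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}

\title{On transcendence measures of numbers generated by automata with advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a real number whose digits are generated by a finite automaton with advice, or equivalently by any sequence of constant length substitutions from a finite set, is rational, a Liouville number or an $S$-number. In general no functional equation is available for these numbers. We replace it by a zero estimate for algebraic functions, obtained from holomorphic motions, and transfer this estimate to algebraic numbers by Hermite--Pad\'e approximation.
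\end{abstract}

\section{Introduction and results}

Our purpose is to locate in Mahler's classification the numbers
\begin{equation}\label{xi}
\xi=\sum_{n\ge0}a_nb^{-n},
\end{equation}
where $b\ge2$ is an integer and $(a_n)$ is a sequence of integers of the following kind. A \emph{scale} is a sequence $1=Q_0,Q_1,\dots$ whose ratios $Q_{k+1}/Q_k$ are integers between $2$ and some integer $q$. The sequence $(a_n)$ has \emph{width at most $r$} on this scale if, for every $k$, there are at most $r$ distinct words among the blocks
\[
a_{mQ_k}a_{mQ_k+1}\cdots a_{(m+1)Q_k-1},\qquad m=0,1,\dots .
\]
Thus $(a_n)$ is produced by a sequence of constant length substitutions on $r$ letters, with no condition on the order in which they are applied. A factor of length $n\le Q_k$ lies in two consecutive blocks. Hence the number $p(n)$ of factors of length $n$ satisfies
\begin{equation}\label{compl}
p(n)\le qr^2n .
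\end{equation}

Let $w_d(\xi)$ be the supremum of the $w$ for which $0<|P(\xi)|<H(P)^{-w}$ has infinitely many solutions $P\in\mathbb Z[X]$ of degree at most $d$, where $H$ is the naive height. A transcendental $\xi$ is an $S$-number if $w_d(\xi)=O(d)$, a $U$-number if some $w_d(\xi)$ is infinite, and a $T$-number otherwise. It is a Liouville number if $w_1(\xi)=\infty$.

Adamczewski and Bugeaud \cite{AB07,AB11} proved that an irrational number with $p(n)=O(n)$ is transcendental and satisfies
\[
w_d(\xi)\le\max\{w_1(\xi),(2d)^{c(\log3d)(\log\log3d)}\}.
\]
This leaves open whether it can be a $T$-number. We answer the question for all sequences of bounded width. The underlying measure is Theorem \ref{general} in Section 4, and we begin with its consequences.

\subsection{Automata with advice}
Consider a finite automaton which reads the digits of $n$ and returns $a_n$, and whose transition rule may depend arbitrarily on the position of the digit. Such an automaton is said to have \emph{advice}. If the most significant digits are read first, a block is determined by the current state, so the width is bounded. Conversely, the blocks of a sequence of bounded width can serve as states.

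\begin{theorem}\label{main}
Let $(a_n)$ have width at most $r$ on a scale with ratios at most $q$. Then $\xi$ is rational, a Liouville number or an $S$-number. More precisely, an irrational $\xi$ is transcendental and
\[
w_d(\xi)\le w_1(\xi)+C_0d\qquad(d\ge1),
\]
where $C_0$ depends only on $r$ and $q$.
\end{theorem}

On a fixed scale, a termwise sum of sequences of bounded width again has bounded width. So, for fixed $b$, the $\mathbb Q$-vector space spanned by all these numbers contains no $T$-number.

\subsection{Automatic numbers}
Becker conjectured that irrational automatic numbers are $S$-numbers, see \cite[Section 5]{AF26}. Galochkin \cite{Ga} treated those coming from a Mahler equation of order one. In general, Adamczewski and Cassaigne \cite{AC} showed that they are not Liouville numbers, and Adamczewski and Faverjon \cite{AF26} obtained $w_d(\xi)=O(d^{\tau})$, where $\tau$ is the transcendence degree of the associated Mahler system. The conjecture is the case of constant advice.

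\begin{theorem}\label{becker}
Every irrational automatic real number is an $S$-number.
\end{theorem}

\subsection{The Golay--Rudin--Shapiro sequences}
For arbitrary signs $\epsilon_k=\pm1$, put $G_0=G_0^*=1$ and
\[
G_{k+1}=G_k+\epsilon_kz^{2^k}G_k^*,\qquad G_{k+1}^*=G_k-\epsilon_kz^{2^k}G_k^* .
\]
The $G_k$ converge to a series $G_\epsilon(z)$ with coefficients $\pm1$.

\begin{theorem}\label{golay}
For every choice of signs and every $b\ge2$, the number $G_\epsilon(1/b)$ is an $S$-number.
\end{theorem}

In Section 2 we compare a rational function with the moving conjugates of an algebraic function. Holomorphic motions were applied to moving targets by Yamanoi \cite{Ya}, and we combine them with the similarity principle of Bers and Vekua \cite{Ve}. Section 3 derives the zero estimate. Section 4 passes from numbers to functions in an ultrapower, in the spirit of Robinson and Roquette \cite{RR}. The auxiliary polynomial there has the block values as additional variables. This device comes from \cite{LP,AF23}, and it is related to the graded Pad\'e approximations of \cite{Ch}. Section 5 deduces Theorems \ref{main}--\ref{golay}.

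The constant $C_0$ comes from a compactness argument and is not explicit. We use the equal lengths of the blocks in an essential way, and we do not settle the question for all sequences with $p(n)=O(n)$.

\section{Tangency functions}

We write $\theta=z\,d/dz$, $\ord$ for the order at $z=0$ and $\D$ for the unit disc. The constants $c_1,c_2,\dots$ are absolute. Riesz masses are normalized so that $\log|z|$ has mass $1$.

A \emph{holomorphic motion} is a family of injections $H_t:\C\to\C$, $t\in\D$, with $H_0=\mathrm{id}$, such that every \emph{leaf} $t\mapsto H_t(x)$ is holomorphic. We need two known facts, see \cite[Chapter 12]{AIM}.
\begin{itemize}
\item Each $H_t$ is a quasiconformal homeomorphism of $\C$. Its Beltrami coefficient $\mu_t$ is holomorphic in $t$, and $\|\mu_t\|_\infty\le|t|$.
\item Finitely many holomorphic functions on $\D$ with disjoint graphs are leaves of some motion (S\l odkowski \cite{Sl}).
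\end{itemize}
Let $v(t,X)$ be the derivative at $t$ of the unique leaf through $(t,X)$.

\begin{lemma}\label{sim}
Let $f$ be meromorphic in $\D$. There is a continuous function $\varphi$ on $|t|<3/4$, with $|\varphi(t)|\le c_1|t|^{1/2}$, such that $e^{-\varphi}\bigl(f'-v(t,f)\bigr)$ is holomorphic there outside the poles of $f$.
\end{lemma}

\begin{proof}
Suppose first that the motion is a smooth family of diffeomorphisms. Since $v(t,H_t(x))=\partial_tH_t(x)$ is holomorphic in $t$, we have $v_{\bar t}+v_{\bar X}\bar v=0$. Differentiating the same identity in $x$ and $\bar x$, and applying the Schwarz--Pick lemma, we get
\[
|v_{\bar X}(t,H_t(x))|=\frac{|\partial_t\mu_t(x)|}{1-|\mu_t(x)|^2}\le\frac1{1-|t|^2}.
\]
Hence $D=f'-v(t,f)$ satisfies $D_{\bar t}=-v_{\bar X}\overline D$. Define $D_{\bar t}/D$ to be $0$ at zeros of $D$ and poles of $f$. This function is bounded by $3$ on $|t|<3/4$. Let $\varphi$ be its Cauchy transform over that disc, normalized by $\varphi(0)=0$. Then $\varphi$ is H\"older of exponent $1/2$ with an absolute constant, and $e^{-\varphi}D$ is holomorphic outside the poles.

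In general, truncate and mollify $\mu_t$ in the variable $x$. Solve the Beltrami equation, keeping the values $H_t(0)$ and $H_t(1)$. This gives smooth holomorphic motions \cite{ES} which converge locally uniformly to $H$. Their functions $v$ also converge locally uniformly, and the Arzel\`a--Ascoli theorem supplies $\varphi$.
\end{proof}

Let now $g\in\C((z))$ be a root of an irreducible polynomial $P(z,X)$ of degree $e\ge2$ in $X$ and degree $N$ in $z$. We put $B(g)=eN$.

\begin{lemma}\label{tang}
Let $A,\Lambda\in\C[z]$, with $R=A/\Lambda$ non-constant and $\ord(\Lambda g-A)\ge T\ge0$. Put
\[
n=\deg\Lambda+\max\{\deg A,\deg\Lambda\}+c_2B(g).
\]
There are a polynomial $\Pi\ne0$ of degree at most $c_2B(g)$ and a subharmonic function $U\not\equiv-\infty$ on $\C$ with the following properties.
\begin{itemize}
\item[(i)] We have $U(z)\le n\log|z|+O(1)$ as $z\to\infty$, and the Riesz mass of $U$ in $\C^*$ is at most $n-T$.
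\item[(ii)] Suppose that $U(z_0)>-\infty$ and that $z\Pi(z)\neq0$ for $|z-z_0|<s$. Then there is a holomorphic function $G$ on $|z-z_0|<s/2$ such that $G(z_0)\ne0$,
\[
\log|G(z)/G(z_0)|\le U(z)-U(z_0)+c_2,
\]
and, at every zero $\zeta$ of $\Lambda$ in this disc,
\[
G(\zeta)=(\Pi A\,\theta\Lambda)(\zeta)\,\bigl(1+O(|\zeta-z_0|^{1/2}s^{-1/2})\bigr)
\]
with an absolute implied constant.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $z_*\in\C^*$ where $\Lambda$, $R'$, $P(z,R)$ and the resultant $\mathrm{Res}_X(P,P_X)$ are non-zero. We call the roots of $P$ and the constant $R(z_*)$ the \emph{targets}. There is a non-empty set $\Sigma\subset\C^*\setminus\{z_*\}$ of at most $3B(g)$ points such that the targets are finite and distinct on $\Omega=\C^*\setminus\Sigma$. Let $\lambda\,|dz/z|$ be the hyperbolic metric of $\Omega$.

Consider all pairs $(\pi,H)$, where $\pi:\D\to\Omega$ is a universal covering and $H$ is a motion having the lifted targets as leaves. For such a pair put
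\[
\Psi(t)=\Lambda(z)^2\,(\theta R-\theta L)(z),\qquad z=\pi(t),
\]
where $L$ is the leaf through $(t,R(z))$, regarded locally as a function of $z$. Let $M(z)$ be the supremum of $|\Psi(t)|$ over all pairs and all $t\in\pi^{-1}(z)$. Composing with automorphisms of $\D$ shows that it suffices to take $t=0$. At $z_*$ the leaf $L$ is constant, so $M(z_*)>0$.

Take two roots $g_1,g_2$ of $P$ and put $Y=(R-g_1)/(g_2-g_1)$. If $L\ne g_1,g_2$, then $y=(L-g_1)/(g_2-g_1)$ omits $0$ and $1$ on $\D$. The hyperbolic density of $\C\setminus\{0,1\}$ is at least $1/(c_3|y|(1+|\log|y||))$, see \cite{He}. Therefore $|\theta y|\le c_3\lambda|y|(1+|\log|y||)$. At the point under consideration $y=Y$ and $\theta R-\theta L=(g_2-g_1)(\theta Y-\theta y)$. Thus
\begin{equation}\label{M}
M\le|\Lambda^2(R-g_1)|\,\bigl(|\theta Y/Y|+c_3\lambda(1+|\log|Y||)\bigr),
\end{equation}
with the right side extended by continuity. In particular $M$ is locally bounded. The bound for $\theta y$ also shows that $\Lambda^2\theta L\to0$ at a zero of $\Lambda$. So $\Psi$ is continuous there, with value $-A\,\theta\Lambda$.

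By Lemma \ref{sim}, $\Psi=e^{\varphi}G_{\pi,H}$ with $G_{\pi,H}$ holomorphic on $|t|<3/4$. Fix an integer $c_4\ge16c_1$ and define
\[
U_0(z)=\sup\{\log|G_{\pi,H}(t)|-c_4|t|^2:\ \pi(t)=z,\ |t|\le1/2\}.
\]
Then $\log M\le U_0\le\log M+c_1$. The terms with $|t|\ge1/4$ are at most $\log M$ and may be omitted. Hence, near any point, $e^{U_0}$ is the supremum of an equicontinuous family of functions $|G_{\pi,H}(t(z))|e^{-c_4|t(z)|^2}$, with $t(z)$ a local inverse of $\pi$. We have $\lambda=2|zt'(z)|/(1-|t|^2)$, and $-|t|^2-\log(1-|t|^2)$ is subharmonic. It follows that $U_0+c_4\log\lambda$ is subharmonic on $\Omega$.

For $a\in\Sigma$, let $m_a$ be the order at $a$ of the leading coefficient of $P$. Near $a$ we have $\lambda=O(1/|(z-a)\log|z-a||)$, and \eqref{M} gives $M=O(|z-a|^{-m_a-1})$. Put
\[
\Pi=\prod_{a\in\Sigma}(z-a)^{m_a+c_4+1},\qquad U=U_0+c_4\log\lambda+\log|\Pi|.
\]
Then $U$ extends subharmonically across $\Sigma$. Near $0$ and $\infty$ we have $\lambda=O(1/|\log|z||)$. At $0$, inequality \eqref{M} with $g_1=g$ gives $U\le T\log|z|+O(1)$, so $U$ extends with mass at least $T$ there. At $\infty$ the roots are $O(|z|^N)$, and \eqref{M} gives the stated growth. This proves (i).

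For (ii), choose a pair with $\pi(0)=z_0$ and $|\Psi(0)|\ge M(z_0)/2$. The local inverse $t(z)$ is univalent on $|z-z_0|<s$ and satisfies $|t(z)|\le|z-z_0|/s$. By Koebe's distortion theorem, $\lambda(z_0)/\lambda(z)$ is bounded by an absolute constant for $|z-z_0|<s/2$. So $G(z)=-\Pi(z)G_{\pi,H}(t(z))$ has the required properties.
\end{proof}

\section{Fundamental lemma}

We first describe a subharmonic function near a typical point of the unit circle. Let $m_s(f)$ denote the area mean of $f$ over $|w|\le s$.

\begin{lemma}\label{typ}
Let $U\not\equiv-\infty$ be subharmonic on $\C$, with $U\le n\log|z|+O(1)$ at $\infty$ and with Riesz mass $n_*$ in $\C^*$. For $y$ uniformly distributed in $[0,2\pi]$ put $U_y(w)=U(e^{iy+w})-U(e^{iy})$. Let $s,K>0$.
\begin{itemize}
\item[(i)] The mean $m_s(U_y)$ is non-negative, and its expectation is at most $2n_*s/(3\pi)$.
\item[(ii)] The probability that $\sup_{|w|\le s}U_y>Kns$ is at most $c_5/K$.
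\end{itemize}
\end{lemma}

\begin{proof}
A unit mass at distance $xs$ from the centre contributes $k(x)=-\log x-(1-x^2)/2$ to $m_s(U_y)$ if $x<1$, and nothing otherwise. The function $k$ is non-negative and decreasing, and $2\int_0^1k=4/3$. Fubini's theorem gives (i).

Up to a linear function of $\mathrm{Re}\,w$ of slope at most $n$, the function $U(e^w)$ is an integral, of total mass at most $n$, of functions $\log|2\sinh((w-\alpha)/2)|+\mathrm{const}$. Each of these increases with $|\mathrm{Re}(w-\alpha)|$ and has vertical mean $|\mathrm{Re}(w-\alpha)|/2+\mathrm{const}$. Move every $\alpha$ with $|\mathrm{Re}\,\alpha|<4s$ horizontally to the line $\mathrm{Re}\,\alpha=6s$. We obtain a majorant $\widetilde U$ on $|\mathrm{Re}\,w|\le s$, whose excess on the imaginary axis has mean at most $3ns$. Markov's inequality handles this excess.

Apart from the linear term, $2\partial_w\widetilde U=\psi_1-\psi_2$. Here $\psi_1$ and $\psi_2$ are $2\pi i$-periodic and holomorphic, with non-negative real parts, on $\mathrm{Re}\,w>-4s$ and $\mathrm{Re}\,w<4s$ respectively. Their limits at infinity lie in $[0,n]$. Kolmogorov's weak type inequality shows that $|\psi_j(iy)|>Kn$ has probability $O(1/K)$. The Schwarz lemma gives $|\psi_j(iy+w)|\le2|\psi_j(iy)|$ for $|w|\le s$, and (ii) follows.
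\end{proof}

The \emph{letter series} of a word $\omega_0\omega_1\cdots$ on $\{1,\dots,r\}$ are $f_l(u)=\sum_{\omega_j=l}u^j$.

\begin{lemma}\label{fund}
For integers $r,\kappa\ge2$ there is $\delta=\delta(r,\kappa)\in(0,1)$ with the following property. Let $f_1,\dots,f_r$ be the letter series of a word with $p(n)\le\kappa n$ for all $n\ge1$. Let $Q\geq1$ be an integer, and let $V_0\ne0,V_1,\dots,V_r\in\C[z]$ have degrees at most $2Q$. If $g\in\C((z))$ is algebraic and not rational, and $B(g)\le\delta Q$, then
\[
\ord\Bigl(V_0g-\sum_{l=1}^rV_l(z)f_l(z^Q)\Bigr)\le Q/\delta .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such data, indexed by $\nu\to\infty$, in which $B(g)/Q\to0$ and the order divided by $Q$ tends to $\infty$. We pass to subsequences freely, and so assume that the words converge letter by letter. There is a uniformly recurrent word $\omega$ all of whose factors occur in the limit word. Let $\phi_l$ be its letter series. Number them so that $1,\phi_1,\dots,\phi_\rho$ is a basis of the $\C(u)$-span of $1,\phi_1,\dots,\phi_r$, and write
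\[
\Lambda_0\phi_l=\lambda_{l0}+\sum_{a=1}^{\rho}\lambda_{la}\phi_a
\]
with polynomials $\Lambda_0\ne0$ and $\lambda_{la}$. In this proof $c$ denotes various constants depending only on $r$, $\kappa$ and these polynomials.

\medskip\noindent\emph{Step 1: a rational approximation.}
Put $u=z^Q$, $\Lambda_1=V_0\Lambda_0(u)$ and $V_a^*=\sum_lV_l\lambda_{la}(u)$. These polynomials in $z$ have degrees at most $cQ$. The prefix of $\omega$ of length $n$ occurs in the limit word at some position $i_0=i_0(n)$. Therefore, for large $\nu$,
\begin{equation}\label{pre}
\Lambda_1g=A_0+u^{i_0}\sum_{a=1}^\rho V_a^*\phi_a(u)+O(u^{i_0+n}),\qquad\deg A_0\le(i_0+c)Q .
\end{equation}
A constant approximates $g$ to order at most $B(g)=o(Q)$. So the quotients $A/\Lambda$ to which we apply Lemma \ref{tang} are non-constant.

If all $V_a^*$ vanish, Lemma \ref{tang}(i) for $A_0/\Lambda_1$ gives a mass at most $(c-n)Q$. This is absurd for large $n$. We may thus assume that they do not all vanish. Then $\rho\ge1$, and $\omega$ is not periodic.

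For each $m$, two of the first $\kappa m+1$ factors of $\omega$ of length $m$ coincide, say at positions $i_1$ and $i_1+p$. Here $p\le\kappa m$. Since $\omega$ is uniformly recurrent and not periodic, $p\to\infty$ with $m$. We fix $m$ so that $p$ is as large as needed below. We have
\[
\phi_a=\frac{P_a}{1-u^p}+O(u^{i_1+p+m}),\qquad \deg P_a<i_1+p,
\]
and modulo $1-u^p$ the polynomial $P_a$ is the part of $\phi_a$ with exponents in $[i_1,i_1+p)$.

Take $n=i_1+p+m$ in \eqref{pre}, and apply Lemma \ref{tang} with
\[
\Lambda=(1-u^p)\Lambda_1,\qquad A=(1-u^p)A_0+u^{i_0}\sum_aV_a^*P_a(u).
\]
Put $\varepsilon=1/\kappa$. The resulting function $U$ has growth $O(Q)\log|z|$, and its mass in $\C^*$ is at most
\[
(p-m+c)Q\le(1-3\varepsilon/4)pQ .
\]
Let $U'=\log\max_a|\Pi\Lambda_1V_a^*|$. Its growth is at most $cQ\log|z|+O(1)$.

\medskip\noindent\emph{Step 2: a local limit.}
We use the coordinate $z=e^{iy+w/Q}$, and subtract from $U$ and $U'$ their values at $w=0$. Fix an integer $s\ge2\pi r$. By Lemma \ref{typ} and Markov's inequality, the conditions
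\begin{equation}\label{good}
m_s(U)\le\Bigl(1-\frac\varepsilon2\Bigr)p\,\frac{2s}{3\pi},\qquad m_s(U')\le cs,\qquad\sup_{|w|\le4s}\max\{U,U'\}\le Ks
\end{equation}
hold together with probability at least $\varepsilon/8$. Indeed, the first has probability at least $\varepsilon/4$, and we take $c$ and $K$ large. The constant $K$ may depend on $m$, but not on $s$ or $\nu$. With probability tending to $1$, the distance from $e^{iy}$ to the zeros of $\Pi$ exceeds $(Q/B(g))^{1/2}/Q$.

The set of $s$ satisfying \eqref{good} is a random point of $\{0,1\}^{\mathbb N}$. The support of a weak limit of its distributions contains an infinite set $\mathcal S$. By a diagonal choice we obtain centres $y=y_\nu$ at the stated distance from the zeros of $\Pi$, such that each $s\in\mathcal S$ satisfies \eqref{good} for all large $\nu$.

Divide the function $G$ of Lemma \ref{tang}(ii) by its value at the centre. Divide the $\Pi\Lambda_1V_a^*$ by their largest modulus there. By Montel's theorem these functions converge to entire functions $\Psi,Z_1,\dots,Z_\rho$ of $w$, with $\Psi(0)=1$ and the $Z_a$ not all zero. Also $u$ converges to $u_0e^w$ with $|u_0|=1$, and we keep the name $u$ for this limit.

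Call a set $w_0+2\pi i\mathbb Z$ a \emph{progression}. For an entire function $\Phi\ne0$, let $\mathcal N(\Phi)$ be the number of progressions on which it vanishes, each counted with the least multiplicity along it. Dividing by the corresponding factors $e^w-e^{w_0}$ shows that
\[
\liminf_{s\to\infty}\frac{3\pi}{2s}\,m_s(\log|\Phi|)\ge\mathcal N(\Phi).
\]
The last condition in \eqref{good} gives $m_{4s}(|U|)\le2Ks$, and then the Riesz decomposition gives $m_{2s}(|\nabla U|)=O(K)$. Hence replacing $U$ by $\max_{0\le l\le r}U(w+2\pi il)$ changes $m_s(U)$ by a quantity bounded independently of $s$. The same holds for $U'$.

Let $\Phi\neq0$ be a polynomial in the translates of $\Psi$ and the $Z_a$ by $2\pi il$, $0\le l\le r$. Letting $\nu\to\infty$ and then $s\to\infty$ in $\mathcal S$, we obtain:
\begin{itemize}
\item[(a)] $\mathcal N(\Phi)$ is finite;
\item[(b)] $\mathcal N(\Phi)\le c$, if $\Phi$ is a form of degree at most $r$ in the translates of the $Z_a$;
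\item[(c)] $\mathcal N(\Phi)\le\Gamma:=(1-\varepsilon/2)p+c$, if $\Phi$ is a linear form in the translates of $\Psi$ whose coefficients are such forms of one degree.
\end{itemize}
Since $p$ is large, $\Gamma<p$.

On the $p$ progressions where $u^p=1$, the last formula of Lemma \ref{tang} gives in the limit $\alpha\Psi=\alpha'u^{i_0}\sum P_a(u)Z_a$, with constants $(\alpha,\alpha')\ne(0,0)$. By (c), $\alpha'\neq0$. We replace $\Psi$ by $\alpha\Psi/\alpha'$, which may be zero. Then
\begin{equation}\label{interp}
\Psi=u^{i_0}\sum_aP_a(u)Z_a\qquad\text{wherever }u^p=1 .
\end{equation}

\medskip\noindent\emph{Step 3: determinants.}
Write $[F_1,\dots,F_k]=\det\bigl(F_j(w+2\pi il)\bigr)_{1\le j\le k,\,0\le l<k}$. This Casorati determinant vanishes identically exactly when the $F_j$ are linearly dependent over the field of $2\pi i$-periodic meromorphic functions. After renumbering, let $Z_1,\dots,Z_k$ be a basis of the span of the $Z_a$ over this field. By \eqref{interp}, $[\Psi,Z_1,\dots,Z_k]$ vanishes on $p$ progressions. By (c) it is zero, so $\Psi$ lies in the same span.

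Put
\[
\Phi_0=[\Psi,Z_2,\dots,Z_k],\qquad\Phi_a=[Z_a,Z_2,\dots,Z_k]\quad(1\le a\le\rho).
\]
Then $\Phi_1\ne0$, and all quotients $\Phi_a/\Phi_1$, $a\geq0$, are meromorphic functions of $u\in\C^*$. By (a), each non-constant one takes every finite value finitely often. By Picard's theorem they are rational.

Dividing $\Phi_1$ by a polynomial in $u$, we get an entire function $E$ which vanishes on no whole progression. Then $\Phi_a=E\,\pi_a(u)$ for $0\le a\le\rho$. The rational functions $\pi_a$ have no poles in $\C^*$, so they are Laurent polynomials, and $\pi_1\ne0$. By (c), the exponents of $\pi_0$ lie in an interval of length $\Gamma$. By (b), applied to a generic linear combination, the exponents of $\pi_1,\dots,\pi_\rho$ lie in a common interval of length $c$. Moving a power of $u$ into $E$, we take this interval to be $[0,c]$, with $c$ an integer. Now \eqref{interp} yields
\[
\pi_0\equiv u^{i_0}\sum_{a\ge1}\pi_aP_a\pmod{1-u^p}.
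\]
Modulo $1-u^p$, the left side has at least $\varepsilon p/2-c$ cyclically consecutive zero coefficients. Hence the series $\sum_{a\ge1}\pi_a\phi_a$ has at least $\varepsilon p/4-c$ consecutive zero coefficients.

For $j\ge c$, the $j$-th coefficient of this series depends only on $\omega_{j-c}\cdots\omega_j$. If $p$ is large, uniform recurrence shows that every factor of length $c+1$ occurs within the run of zeros. So the series is a polynomial. This contradicts the independence of $1,\phi_1,\dots,\phi_\rho$.
\end{proof}

\section{General theorem}

\begin{theorem}\label{general}
There is a constant $C=C(r,q)$ with the following property. Let $\xi$ be given by \eqref{xi}, where $(a_n)$ has width at most $r$ on a scale with ratios at most $q$. For every $d\ge2$ there is $H_0$ such that
\[
|\xi-\beta|>H^{-Cd},\qquad H=\max\{H(\beta),H_0\},
\]
for all algebraic numbers $\beta$ of degree $d$.
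\end{theorem}

We may assume $r\ge2$. Put $C=q\lambda$ and $T=\lambda d$, where the integer $\lambda$ is large in terms of $r$ and $q$. Suppose that the assertion fails for $d$. Then there are $N_\nu=Q_{k_\nu}\to\infty$ and numbers $\beta_\nu$ of degree $d$ with
\[
H(\beta_\nu)\le b^{N_\nu},\qquad|\xi-\beta_\nu|\le b^{-TN_\nu}.
\]

We identify sequences modulo a non-principal ultrafilter, and take limits along it. Let $\K$ be the field of sequences of rational numbers of height $b^{O(N_\nu)}$. For a complex sequence $x$, and for $x_1,\dots,x_D\in\K$, put
\[
\val x=-\lim\frac{\log_b|x_\nu|}{N_\nu},\qquad\hgt(x_1,\dots,x_D)=\lim\frac{\log_bH(1:x_{1,\nu}:\dots:x_{D,\nu})}{N_\nu}.
\]
Then $\val$ is a valuation on $\K$, and $|\val x|\le\hgt x$ for $x\in\K^*$. The element $\beta=(\beta_\nu)$ has degree $d$ over $\K$. Liouville's inequality reads
\begin{equation}\label{liou}
P(\beta)=0\quad\text{or}\quad\val P(\beta)\le d\hgt P+\deg P\qquad(P\in\K[X]).
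\end{equation}

The elements with $\hgt=0$ form a field $\Bbbk$. For $j\ge0$, the ratio $Q_{k_\nu}/Q_{k_\nu-j}$ is a constant integer $n_j\ge2^j$ along the ultrafilter. Put $z=(b^{-N_\nu})$, $z_j=(b^{-N_\nu/n_j})=z^{1/n_j}$ and $\M=\bigcup_j\Bbbk(z_j)$. Each $z_j$ is transcendental over $\Bbbk$, and $\val=\ord$ on $\M$. Orders and degrees are always measured in $z$.

Label the blocks of level $k_\nu-j$ by $1,\dots,r$. Let $W^{(j)}=(W_1^{(j)},\dots,W_r^{(j)})\in\K^r$ be their values in base $b$, formed as in \eqref{xi}, with $0$ for an unused label. Then $\hgt W^{(j)}\le1/n_j$ and $\val W_l^{(j)}\ge0$. Let $f_l^{(j)}$ be the letter series of the limit of the words of labels. The sums over the first $TN_\nu$ terms of \eqref{xi} define an element
\begin{equation}\label{xiprime}
\xi'=\sum_lW_l^{(j)}\,\bigl[f_l^{(j)}(z_j)\bigr]_{<T},\qquad\val(\xi'-\beta)\ge T,
\end{equation}
where the bracket keeps the terms of order less than $T$.

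The $\M$-span of $W^{(j)}$ increases with $j$, so it is constant for large $j$. We consider only such $j$. The field $\F=\M(W^{(j)})$ is then independent of $j$. So is the $\M$-span $\mathcal W_n$ of the monomials of degree at most $n$ in $W^{(j)}$. For large $n$, its dimension is a polynomial in $n$ of degree $s=\mathrm{tr.deg}(\F/\M)$. From now on, $o(1)$ refers to $j\to\infty$ with everything else fixed.

\begin{lemma}\label{pade}
Let $x_1,\dots,x_D\in\K$ satisfy $\hgt(x_1,\dots,x_D)\le\eta$, where $\eta>0$. Suppose that some $G_i\in\M$, not all zero, satisfy
\[
\val\sum G_ix_i>\min_i\ord G_i+(3D+1)\eta .
\]
Then $\sum p_ix_i=0$, where the $p_i$ are polynomials over $\Bbbk$ in some $z_k$, not all zero, of degree at most $3D\eta$.
\end{lemma}

\begin{proof}
Normalize $\min\ord G_i=0$. Take $k$ so large that all $G_i\in\Bbbk(z_k)$ and $2\eta<m/n_k\le3\eta$ for some integer $m$. There is a non-zero polynomial $p_0$ of degree at most $Dm/n_k$ such that no $p_0G_i$ has a term of order in $(Dm/n_k,(D+1)m/n_k]$. Let $p_i$ be the part of $p_0G_i$ before this gap. These parts are not all zero. The element $x=\sum_{i\geq1} p_ix_i$ satisfies $\hgt x\le Dm/n_k+\eta<\val x$, so $x=0$.
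\end{proof}

For each $j$, choose a transcendence basis $t=(t_1,\dots,t_s)$ of $\F/\M$ among the $W^{(j)}_l$. We regard the $t_i$ as constants, so that the elements of $\F$ become algebraic functions of $z$ over $\Bbbk(t)$. Let $h$ be the absolute function field height, with $h(z)=1$. Let $\sigma$ run over the $\M(t)$-embeddings of $\F$ into the Puiseux series in $z$ over $\overline{\Bbbk(t)}$. Both $h$ and $\sigma$ depend on $j$.

\begin{lemma}\label{transfer}
Each $W_l^{(j)}$ is a root of a non-zero polynomial over $\Bbbk[z_k,t]$, for some $k$, whose degrees in $t$ and in the unknown are bounded and whose degree in $z$ is $O(1/n_j)$. In particular, $[\F:\M(t)]$ is bounded and $h(W^{(j)})=o(1)$. Moreover, $\ord\sigma x=\val x+o(1)$ for every fixed $x\in\F^*$, uniformly in $\sigma$.
\end{lemma}

\begin{proof}
For a fixed large $n$, there are more than $\dim\mathcal W_n$ monomials of degree at most $n$ in the $s+1$ quantities $t,W_l^{(j)}$. So they are dependent over $\M$, and Lemma \ref{pade} gives the first assertion.

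For the second we may assume that $x\in\mathcal W_n$ for some $n$. Expand $x$ in a basis of monomials in $W^{(j)}$. By Lemma \ref{pade}, the coefficients have order at least $\val x-o(1)$. By the first assertion, $\ord\sigma W_l^{(j)}\ge-o(1)$. Thus $\ord\sigma x\ge\val x-o(1)$.

For a fixed large $n'$, the codimension of $x\mathcal W_{n'}$ in $\mathcal W_{n+n'}$ is less than the number of monomials in $t$ of degree at most $n+n'$. Hence $xx'=y\in\M[t]$ for some non-zero $x'\in\mathcal W_{n'}$. Now $\ord\sigma y$ is the least order of a coefficient of $y$, and this is at most $\val y$. The lower bound just proved is uniform on $\mathcal W_{n'}$. Applying it to $x'$ gives $\ord\sigma x\le\val x+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
\emph{Step 1: $\beta$ is algebraic over $\F$.}
Put $L=16d$, and fix $n$ with $\dim\mathcal W_{n+L}\le2D$, where $D=\dim\mathcal W_n$. Choose bases of $\mathcal W_n$ and $\mathcal W_{n+L}$ consisting of monomials in $W^{(j)}$, and call the first one $x_1,\dots,x_D$. By Lemma \ref{pade}, for large $j$, the coordinates of the elements $x_i\xi'^l$, $l\le L$, in the second basis have order at least $-1$. They lie in $\Bbbk(z_k)$ for some large $k$. We seek
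\[
P(X)=\sum_{i=1}^D\sum_{l=0}^Lp_{il}\,x_iX^l\ne0,\qquad p_{il}\in\Bbbk[z_k],\quad\deg p_{il}\le8,
\]
such that all coordinates of $P(\xi')$ have order at least $3L$. There are more than $8(L+1)Dn_k$ unknowns and at most $2(3L+1)Dn_k$ conditions, so $P$ exists.

For large $j$ we have $\hgt P\le9$ and $h(P)\le9$. Since $\val P(\beta)\ge\min\{48d,T\}>25d$, inequality \eqref{liou} gives $P(\beta)=0$.

Let $S$ be the monic minimal polynomial of $\beta$ over $\F$, and let $e$ be its degree. As $S$ divides $P$, we obtain for all large $j$
\begin{equation}\label{S}
d\le e\le16d,\qquad\hgt S\le9,\qquad h(\beta)\le9/e .
\end{equation}
We have $\val S(\xi')\ge T-9$. Also $\val S'(\xi')=\val S'(\beta)\le25d$, by \eqref{liou} and \eqref{xiprime}. Apply Lemma \ref{transfer} to $S'(\xi')/S(\xi')$, and expand $S'/S$ in partial fractions. We find that every $\sigma$ extends to $\F(\beta)$ in such a way that
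\begin{equation}\label{close}
\ord\sigma(\beta-\xi')\ge T':=T-35d .
\end{equation}
We fix these extensions. They form a proportion $1/e$ of all the embeddings of $\F(\beta)$ over $\M(t)$. The product formula therefore gives
\begin{equation}\label{prod}
\min_\sigma\ord\sigma x\le e\,h(x)\qquad(x\in\F(\beta)^*).
\end{equation}

\medskip\noindent\emph{Step 2: removal of the block values.}
Let $\F_0$ be the algebraic closure of $\M$ in $\F$, and put $\M'=\bigcup_m\overline\Bbbk(z^{1/m})$. We claim that $\F_0\subset\M'$. The minimal polynomial over $\M$ of an element of $\F_0$ is defined over some fixed $\Bbbk(z_i)$. If its splitting field ramified above a point other than $0$ and $\infty$, it would ramify above at least $n_k/n_i$ points of the $z_k$-line, for all large $k$. By Lemma \ref{transfer}, the number of these points is $O(n_k/n_j)$. This is impossible for large $j$. A cover of the line branched only at $0$ and $\infty$ is a Kummer cover, which proves the claim.

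The derivations $\partial_i=\partial/\partial t_i$ extend to $\F(\beta)$, and their constants are the elements algebraic over $\M$. On Puiseux series they act coefficientwise, so they do not lower orders. By implicit differentiation, the derivatives of $W^{(j)}$ of order at most $r$ have heights $o(1)$.

Further, $\beta$ is a simple root of some $\partial_X^lP$. The derivatives of this polynomial in $t$ and $X$ of order at most $r$, evaluated at $\beta$, have joint height at most $9+Lh(\beta)\le153$. Hence the $t$-derivatives of $\beta$ of order at most $r$ have heights bounded in terms of $r$ alone.

Choose among the $W_l^{(j)}$ a basis $w_1,\dots,w_\rho$ of their span over $\F_0$. Some generalized Wronskian of the $w_a$, with derivatives of order less than $r$, is non-zero \cite[Chapter II]{Ko}. Inverting its matrix, we get differential operators $E_a$ of order less than $r$, with coefficients of height $o(1)$, such that $E_aw_a=1$ and $E_aw_{a'}=0$ for $a'\ne a$. Put
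\[
\gamma_a=E_a\beta,\qquad F_a=E_a\xi'\in\F_0 .
\]
Then $\xi'=\sum F_aw_a$, and \eqref{close} gives
\begin{equation}\label{gam}
\ord\sigma(\gamma_a-F_a)\ge T'-1 .
\end{equation}
Thus $\partial_i\gamma_a$ and $\beta-\sum\gamma_aw_a$ have order at least $T'-2$ under every $\sigma$. Their heights are bounded in terms of $r$. Since $\lambda$ is large and $e\le16d$, they vanish by \eqref{prod}.

So $\beta=\sum\gamma_aw_a$, with the $\gamma_a$ algebraic over $\M$. Their degrees over $\F_0$ are at most $e$, because $\F_0$ is algebraically closed in $\F$.

To estimate their heights, take $\rho$ embeddings $\tau_l$ of $\overline\M\F$ over $\overline\M$ which send $t$ to independent sets of variables. They preserve heights, and their images are linearly disjoint over $\overline\M$. The Wronskian shows that the $w_a$ are linearly independent over $\overline\M$. Hence $\det(\tau_lw_a)\ne0$. Solving the equations $\tau_l\beta=\sum_a\gamma_a\tau_lw_a$ and using \eqref{S}, we obtain
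\begin{equation}\label{hgam}
h(\gamma_a)\le9r/e+o(1).
\end{equation}

Fix one $\sigma$ and omit it from the notation. Since $\beta\notin\F$, some $\gamma=\gamma_a$ lies outside $\F_0$. It also lies outside $\M'$. Indeed, the automorphisms of the Galois extension $\M'/\F_0$ preserve orders and heights. If $\gamma\in\M'$, its difference from any conjugate has order at least $T'-1>2h(\gamma)$, by \eqref{gam}. This difference is then zero, and $\gamma\in\F_0$.

So the degree $e'$ of $\gamma$ over $\M'$ satisfies $2\le e'\le e$. By \eqref{hgam},
\begin{equation}\label{B}
e'^2h(\gamma)\le145rd .
\end{equation}

\medskip\noindent\emph{Step 3: the zero estimate.}
The elements $c_l=E_aW_l^{(j)}$ belong to $\F_0$ and have joint height at most $1$. By \eqref{xiprime} and \eqref{gam},
\[
\ord\Bigl(\gamma-\sum_lc_lf_l^{(j)}(z_j)\Bigr)\ge T'-1 .
\]
Let $\delta=\delta(r,qr^2)$. Choose $J$ minimal such that $n'=Q_{k_\nu+J}/Q_{k_\nu}$ is at least $145rd/\delta$ along the ultrafilter. Then $n'\le145qrd/\delta$.

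Grouping the blocks into those of level $k_\nu+J$ turns the last sum into $\sum_lc_l'f_l(z^{n'})$. Here the $c_l'\in\M'$ have joint height at most $n'+1$, and the $f_l$ are the letter series of a word satisfying \eqref{compl}.

The field $\overline\Bbbk$ has at most the cardinality of the continuum, so we may embed it in $\C$. Substitute $z=x^m$, with $m$ divisible enough to remove all fractional exponents, and write the $c'_l$ with a common denominator. By \eqref{B}, Lemma \ref{fund} applies to $\gamma$ with $Q=mn'$. It gives
\[
(\lambda-35)d-1=T'-1\le n'/\delta\le145qrd/\delta^2 .
\]
This is false when $\lambda>36+145qr/\delta^2$.
\end{proof}

\section{Proof of Theorems \ref{main}--\ref{golay}}

\begin{proof}[Proof of Theorem \ref{main}]
An algebraic irrational $\xi$ would contradict Theorem \ref{general} with $\beta=\xi$. For transcendental $\xi$, the same theorem shows that Koksma's exponent satisfies $w_d^*(\xi)\le\max\{w_1(\xi),Cd\}$. Since $w_d\le w_d^*+d-1$, see \cite[Chapter 3]{Bu}, we may take $C_0=C+1$.
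\end{proof}

\begin{proof}[Proof of Theorem \ref{becker}]
A $q$-automatic sequence is a letter-to-letter image of a fixed point of a substitution of length $q$, see \cite{Co}. So it has bounded width on the scale $Q_k=q^k$. By \cite{AC}, an automatic number is not a Liouville number. Theorem \ref{main} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{golay}]
The blocks of length $2^k$ are the coefficient words of $\pm G_k$ and $\pm G_k^*$. So the width is at most $4$.

On the unit circle, $|G_k|^2+|G_k^*|^2=2^{k+1}$. A factor of length $n$ is a concatenation of blocks, with at most two of each length $2^k\le n$. Hence its polynomial has modulus at most $10\sqrt n$ on the circle. On the other hand, by Parseval's identity, the polynomial of a word $V$ of $s$ signs has modulus at least $\sqrt s$ at some $s$-th root of unity. If $V^m$ is a factor, then $m\sqrt s\le10\sqrt{ms}$, so $m\le100$.

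Replacing the digits $\pm1$ by $0,1$ changes the number by a rational affine map. By \cite{AB11}, a number whose digits satisfy $p(n)=O(n)$ is neither rational nor a Liouville number if $|UV^x|/|UV|$ is bounded over all prefixes $UV^x$, $x\ge1$. The bound for $m$ ensures this, and Theorem \ref{main} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB07} B. Adamczewski and Y. Bugeaud, On the complexity of algebraic numbers I. Expansions in integer bases, Ann. of Math. 165 (2007), 547--565.
\bibitem{AB11} B. Adamczewski and Y. Bugeaud, Nombres r\'eels de complexit\'e sous-lin\'eaire : mesures d'irrationalit\'e et de transcendance, J. Reine Angew. Math. 658 (2011), 65--98.
\bibitem{AC} B. Adamczewski and J. Cassaigne, Diophantine properties of real numbers generated by finite automata, Compos. Math. 142 (2006), 1351--1372.
\bibitem{AF23} B. Adamczewski and C. Faverjon, A new proof of Nishioka's theorem in Mahler's method, C. R. Math. 361 (2023), 1011--1028.
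\bibitem{AF26} B. Adamczewski and C. Faverjon, A Liouville-type inequality for values of Mahler $M$-functions, arXiv:2604.08208.
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane, Princeton Univ. Press, 2009.
\bibitem{Bu} Y. Bugeaud, Approximation by Algebraic Numbers, Cambridge Univ. Press, 2004.
\bibitem{Ch} G. V. Chudnovsky, On some applications of diophantine approximations, Proc. Nat. Acad. Sci. USA 81 (1984), 1926--1930.
\bibitem{Co} A. Cobham, Uniform tag sequences, Math. Systems Theory 6 (1972), 164--192.
\bibitem{ES} C. J. Earle and A. Schatz, Teichm\"uller theory for surfaces with boundary, J. Differential Geom. 4 (1970), 169--185.
\bibitem{Ga} A. I. Galochkin, Transcendence measure of values of functions satisfying certain functional equations, Mat. Zametki 27 (1980), 175--183.
\bibitem{He} J. A. Hempel, The Poincar\'e metric on the twice punctured plane and the theorems of Landau and Schottky, J. London Math. Soc. (2) 20 (1979), 435--445.
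\bibitem{Ko} E. R. Kolchin, Differential Algebra and Algebraic Groups, Academic Press, 1973.
\bibitem{LP} J. H. Loxton and A. J. van der Poorten, Arithmetic properties of the solutions of a class of functional equations, J. Reine Angew. Math. 330 (1982), 159--172.
\bibitem{RR} A. Robinson and P. Roquette, On the finiteness theorem of Siegel and Mahler concerning diophantine equations, J. Number Theory 7 (1975), 121--176.
\bibitem{Sl} Z. S\l odkowski, Holomorphic motions and polynomial hulls, Proc. Amer. Math. Soc. 111 (1991), 347--355.
\bibitem{Ve} I. N. Vekua, Generalized Analytic Functions, Pergamon Press, 1962.
\bibitem{Ya} K. Yamanoi, Zeros of higher derivatives of meromorphic functions in the complex plane, Proc. London Math. Soc. 106 (2013), 703--780.
\end{thebibliography}
\end{document}
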